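\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=false]{hyperref}

\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\uH}{\underline{H}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Uni}{Uni}
\DeclareMathOperator{\Dieu}{Dieu}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
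\setlist[enumerate]{label=\normalfont(\alph*),itemsep=2pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Dieudonn\'e theory for unipotent groups over a general base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify flat, finitely presented, commutative unipotent groups over an arbitrary $\ZZ_{(p)}$-algebra by perfect complexes over the Cartier ring. This extends the theorem of Demazure and Gabriel over a perfect field, with no restriction on the dimension or the Verschiebung. As an application, we prove the representability of flat cohomology with coefficients in such groups.
\end{abstract}

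\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, and write $W=\varprojlim W_n$ for the group scheme of $p$-typical Witt vectors. All groups in this paper are commutative. Over a perfect field, unipotent groups are described by the following classical result.

\begin{thm}[\cite{DG}, V, \S1, 4.3]\label{DG}
Let $k$ be a perfect field of characteristic $p$. The functor $G\mapsto\varinjlim_n\Hom(G,W_n)$ is an exact anti-equivalence from unipotent algebraic groups over $k$ to finitely generated modules over the Dieudonn\'e ring $W(k)[F,V]$ which are killed by a power of $V$.
\end{thm}

We are interested in families of such groups. Let $A$ be a $\ZZ_{(p)}$-algebra; every local ring is one, for a suitable $p$. We write $\Uni_A$ for the category of group algebraic spaces which are flat and of finite presentation over $A$ and have unipotent geometric fibres. Algebraic spaces appear as soon as one forms quotients of affine group schemes (\cite{Ray}, X). The Dieudonn\'e ring is replaced by the Cartier ring $E_A$, which acts on $W(S)$ for every $A$-algebra $S$. For finite groups there is the following recent theorem.

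\begin{thm}[\cite{KM2}, Theorem A]\label{KM}
Let $p$ be nilpotent in $A$. The functor $\tau^{\leq1}\RHom(\widehat W,-)$ from finite locally free group schemes with connected fibres to the derived category $D(E_A)$ is fully faithful, with an explicit essential image.
\end{thm}

By Cartier duality, this classifies the finite objects of $\Uni_A$ when $p$ is nilpotent. Much less is known about groups which are not finite. Even if $pA=0$ and the Verschiebung vanishes, the classification by $\Hom(G,\Ga)$ in \cite{Pog}, \S8, depends on two conjectures. The first of them, that $\Hom(G,\Ga)$ is flat over $A$, turns out to be false (Example \ref{counter}). The same example shows that the two-term complexes underlying Theorem \ref{KM} do not suffice either. The correct objects are the following.

\begin{defn}\label{dieu}
Let $K$ be the complex $[E_A\xrightarrow{\,\cdot V\,}E_A]$ of left modules, in degrees $-1$ and $0$. Let $\D^c(A)$ be the thick subcategory of $D(E_A)$ generated by $K$; we call its objects \emph{$V$-torsion perfect complexes}. A \emph{Dieudonn\'e complex} is an object $M\in\D^c(A)$ such that, for every geometric point $A\to k$, the complex $E_k\Lot_{E_A}M$ has cohomology in a single degree, namely $0$ if $\operatorname{char}k=p$, and $-1$ if $\operatorname{char}k=0$. They form a full subcategory $\Dieu_A$ of $D(E_A)$.
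\end{defn}

For a perfect ring, $\D^c(A)$ consists of the perfect complexes whose cohomology is $V$-power torsion. For a perfect field, the Dieudonn\'e complexes are the modules of Theorem \ref{DG}. To $M\in\D^c(A)$ we attach the complex of fppf sheaves
\[\G(M)\colon S\longmapsto\RHom_{E_A}(M,W(S)[1]).\]
For instance, $\G(K)=W/VW=\Ga$. Our main result is the following.

\begin{thm}\label{main}
For every $\ZZ_{(p)}$-algebra $A$, the functor $\G$ induces an anti-equivalence of categories
\[\G\colon\Dieu_A\longrightarrow\Uni_A.\]
It commutes with arbitrary base change, and it matches exact triangles of Dieudonn\'e complexes with short exact sequences of groups.
\end{thm}

We denote the quasi-inverse by $\M$. The complex $\M(G)$ determines the co-Lie complex of $G$ and the flat cohomology of $G$ by simple formulas (Corollary \ref{formulas}). Theorem \ref{main} also has consequences which do not mention the Cartier ring. The first replaces the embedding of a unipotent group into a product of Witt groups, which is the basis of Theorem \ref{DG}.

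\begin{thm}\label{structure}
Let $G\in\Uni_A$ and $n\geq0$. There is a bounded complex $U^\bullet$ of finite products of truncated Witt groups $W_m$ over $A$ with $\tau^{\leq n}U^\bullet\cong G$. Moreover, $G$ is the quotient of a flat closed subgroup scheme of such a product by a smooth subgroup space.
\end{thm}

The second is an analogue of Grothendieck's perfectness theorem for coherent cohomology. Direct images are taken on the big fppf sites.

\begin{thm}\label{cohomology}
Let $\pi\colon Y\to\Spec A$ be a proper flat morphism of schemes of finite presentation. Let $G$ be a flat group algebraic space of finite presentation over $Y$ with unipotent geometric fibres. Then $R\pi_*G\cong\G(N)$ for some $N\in\D^c(A)$. In particular:
\begin{enumerate}
\item If $A$ is a field, every $R^i\pi_*G$ is a unipotent algebraic group, and almost all of them vanish.
\item In general, if $R^i\pi_*G$ is a flat algebraic space over $A$ for all $i<n$, then $R^n\pi_*G$ is an algebraic space of finite presentation.
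\end{enumerate}
\end{thm}

Let us place these results among earlier ones. Cartier classified smooth formal groups over any ring by modules over the ring which bears his name; see \cite{Zin}. Oort \cite{Oort} applied this to finite connected groups, by resolving them by formal groups. Theorem \ref{KM}, due to Kothari and Mundinger, is the closest predecessor of Theorem \ref{main}. We owe to it the idea of working in the derived category of $E_A$, with the cone of $V$ as the basic invariant; its authors credit Drinfeld with the construction of their functor. Their earlier paper \cite{KM1} treats $n$-smooth groups. Finite locally free $p$-groups, unipotent or not, were classified over perfect rings by Gabber and Lau \cite{Lau}, and over all $p$-adic bases by Madapusi and Mondal \cite{MM}. We do not treat groups with a multiplicative part.

For groups of positive dimension, the classifications known to us concern special bases or special groups. Schoeller \cite{Sch} treats imperfect fields. Romagny and Tossici \cite{RT} treat smooth groups over dual numbers. Waterhouse and Weisfeiler \cite{WW} treat one-dimensional groups over a discrete valuation ring; see also \cite{WD}. Groups killed by the Verschiebung are studied by Poguntke \cite{Pog} and Zink \cite{ZinV}. For finite flat coefficients, not necessarily unipotent, representability theorems as in Theorem \ref{cohomology} are due to Bragg and Olsson \cite{BO} and, for smooth $\pi$, to Madapusi and Mondal \cite{MM}.

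The main difficulty is the construction of $\M$. The complex $\RHom(G,W)$ is too large, and its canonical truncations need not commute with base change. We work with an approximation $\X(G)$ to it, and show that the truncations of the \emph{fibres} of $\X(G)$ glue to a single complex. The gluing follows the pattern of Beauville and Laszlo \cite{BL}, and gives no finiteness by itself. Finiteness comes from Theorem \ref{finiteness}, which rests on the observation that a sufficiently deep congruence subgroup of an object with trivial generic fibre and perfect co-Lie complex is linear.

In \S\ref{s2} and \S\ref{s3} we set up the categories and the functors $\G$ and $\X$. Fields are the subject of \S\ref{s4}, and \S\ref{s5} shows that $\G$ takes values in $\Uni_A$. Deformation theory is developed in \S\ref{s6}, and the finiteness criterion in \S\ref{s7}. We prove Theorems \ref{main} and \ref{structure} in \S\ref{s8}, and Theorem \ref{cohomology} in \S\ref{s9}. Examples are given in \S\ref{s10}.

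\section{Preliminaries on Cartier modules}\label{s2}

\noindent\textbf{Convention:} The letters $A,B,S$ denote commutative $\ZZ_{(p)}$-algebras. Derived categories are regarded as stable $\infty$-categories \cite{HA}, with cohomological indexing, and limits in them are homotopy limits. Sheaves live on the big fppf site, and $\uH^i$ denotes cohomology sheaves.

\smallskip
The Cartier ring $E=E_A$ consists of the uniquely written sums
\[\sum_{m,n\geq0}V^m[a_{mn}]F^n,\qquad a_{mn}\in A,\]
in which, for each $m$, almost all $a_{mn}$ vanish (\cite{Zin}, Chapter IV). One has $FV=p$, $F[a]=[a^p]F$ and $[a]V=V[a^p]$. The ring acts on the group scheme $W_A$, by Frobenius, Verschiebung and multiplication by Teichm\"uller vectors. Left multiplication by $V$ is injective on $E$. The quotient $T=T_A=E/VE$ is an $(A,E)$-bimodule, free over $A$ with basis $(F^n)_{n\geq0}$.

\begin{defn}
For $N\in D(E)$, put $L(N)=T\Lot_EN[-1]\in D(A)$. A morphism is an \emph{$L$-isomorphism} if $L$ makes it invertible. Let $\D(A)\subseteq D(E)$ be the smallest stable subcategory which contains $K$ and is closed under colimits. We write $N\mapsto N_\tors$ for the right adjoint of the inclusion.
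\end{defn}

The compact objects of $\D(A)$ are those of $\D^c(A)$ (\cite{Nee}, Theorem 2.1). As complexes of abelian groups,
\begin{equation}\label{L}
L(N)=\fib(V\colon N\to N)=\RHom_E(K,N).
\end{equation}
Hence $N_\tors\to N$ is an $L$-isomorphism, and $\RHom_E(M,-)$ inverts $L$-isomorphisms if $M\in\D(A)$. We also have, in degrees $0$ and $1$,
\begin{equation}\label{LK}
L(K)=[T\to T],\qquad 1\mapsto0,\quad F^n\mapsto pF^{n-1}\ \ (n\geq1).
\end{equation}
For $\varphi\colon A\to B$ we write $N_B=\varphi^*N=E_B\Lot_{E_A}N$. This maps $\D(A)$ to $\D(B)$. Its right adjoint $\varphi_*\colon\D(B)\to\D(A)$ is restriction of scalars followed by $(-)_\tors$.

\begin{lemma}\label{basic}\leavevmode
\begin{enumerate}
\item The functor $L\colon\D(A)\to D(A)$ is conservative and preserves limits and colimits. It has a left adjoint $\iota$, which satisfies $\iota(A)=K$ and preserves compact objects.
\item A perfect complex $M$ over $E$ lies in $\D^c(A)$ if and only if $\RHom_E(M,N)=0$ whenever $L(N)=0$.
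\item We have $L(N_B)=B\Lot_AL(N)$ and $L(\varphi_*N')=L(N')$, and $\iota$ commutes with base change.
\item Let $A=\varinjlim A_\lambda$ be a filtered colimit. For $M\in\D^c(A_0)$ and $N\in\D(A_0)$,
\[\varinjlim\RHom(M_{A_\lambda},N_{A_\lambda})=\RHom(M_A,N_A).\]
Every object of $\D^c(A)$ comes from some $\D^c(A_\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{L}, since $K$ is a compact generator of $\D(A)$. In (b), the condition is clearly necessary. If it holds, the map from $M$ to the cone of $M_\tors\to M$ is zero, so $M$ is a retract of $M_\tors$.

The first formula in (c) holds since $T_B=B\otimes_AT_A$, and the second by \eqref{L}. Passing to left adjoints in the second gives the claim on $\iota$. For $M=K$, the formula in (d) follows from (c). It extends to the thick subcategory generated by $K$. So morphisms and idempotents descend, and hence so do all objects of $\D^c(A)$.
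\end{proof}

\begin{defn}
We give $\D(A)$ the $t$-structure for which $\D^{\leq0}(A)$ is generated by $K$ under colimits and extensions (\cite{HA}, 1.4.4.11). By \eqref{L},
\[\D^{\geq a}(A)=\{N\mid L(N)\in D^{\geq a}(A)\}.\]
Its cohomology functors are denoted by $\HH^i$.
\end{defn}

Flat base change is $t$-exact, by Lemma \ref{basic}(c). Base change along a field extension is moreover conservative.

\begin{ex}\label{perfect}
Let $A$ be a perfect $\FF_p$-algebra. Then $V$ is a nonzerodivisor on both sides, $EV=VE$, and $K=E/EV=A[F]$. A complex $N$ with $V$-power torsion cohomology and $L(N)=0$ is zero. Applying this to the cone of $N_\tors\to N$, we see that $\D(A)$ consists exactly of the complexes with $V$-power torsion cohomology. By \eqref{L}, its $t$-structure is the standard one. For an $A$-algebra $S$, the exact sequence
\[0\longrightarrow W(S)\longrightarrow W(S)[V^{-1}]\longrightarrow\varinjlim W_n(S)\longrightarrow0\]
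shows that $(W(S)[1])_\tors=\varinjlim W_n(S)$.
\end{ex}

\begin{ex}\label{zero}
Let $k$ be a field of characteristic $0$. Then $L(K)=k$ by \eqref{LK}, so $L\colon\D(k)\to D(k)$ is a $t$-exact equivalence. Right multiplication by $V$ is surjective on $E$, since $FV=p$ is invertible. Hence the heart consists of the objects of $\D(k)$ with cohomology only in degree $-1$.
\end{ex}

Thus $M\in\D^c(A)$ is a Dieudonn\'e complex if and only if $M_k$ lies in the heart of $\D(k)$ for every residue field $k$ of $A$. This property is stable under base change.

\begin{lemma}\label{fibres}
Let $A$ be noetherian and $Q\in D(A)$. If $k(\mathfrak p)\Lot_AQ\in D^{\geq a}$ for all primes $\mathfrak p$, then $J\Lot_AQ\in D^{\geq a}$ for all $A$-modules $J$. In particular, a complex with vanishing fibres is zero.
\end{lemma}
\begin{proof}
By filtered colimits and prime filtrations, it suffices to treat $J=A/\mathfrak p$. By noetherian induction we may assume the claim for all larger primes. It then holds for the cokernel of $A/\mathfrak p\hookrightarrow k(\mathfrak p)$, and therefore for $A/\mathfrak p$.
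\end{proof}

We say that $N\in\D(A)$ is \emph{fibrewise $\geq a$} if $N_k\in\D^{\geq a}(k)$ for all residue fields $k$. For noetherian $A$, Lemma \ref{fibres} then applies to $L(N)$.

\section{The functors \texorpdfstring{$\G$ and $\X$}{G and X}}\label{s3}

\begin{defn}
For a quasi-compact quasi-separated algebraic space $Y$ over $A$, put
\[\WW(Y)=\Big(\varprojlim_{\Spec S\to Y}W(S)[1]\Big)_\tors\in\D(A).\]
We abbreviate $\WW(\Spec S)$ to $\WW(S)$.
\end{defn}

Since $V$ is injective on $W(S)$ with cokernel $S$, we have $L\WW(Y)=R\Gamma(Y,\OO_Y)$. Base change for coherent cohomology therefore gives
\begin{equation}\label{Wbc}
\WW(Y)_B\xrightarrow{\ \sim\ }\WW(Y_B)\qquad\text{if $Y$ or $B$ is flat over $A$.}
\end{equation}

For $M\in\D^c(A)$, we have $\G(M)(S)=\RHom(M,\WW(S))$. This is a bounded complex of presheaves, and $\G(M_B)$ is its restriction to $B$-algebras. It computes the fppf cohomology of its own sheafification, since this is true for $\G(K)=\Ga$. We do not distinguish between the two. It follows that
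\begin{equation}\label{sections}
R\Gamma(Y,\G(M))=\RHom(M,\WW(Y)).
\end{equation}

\begin{defn}
For $G\in\Uni_A$, let $C(G)$ be the complex of presheaves
\[\ZZ[G^3]\oplus\ZZ[G^2]\longrightarrow\ZZ[G^2]\longrightarrow\ZZ[G]\]
in degrees $-2,-1,0$. The first map is given by
\[[x,y,z]\mapsto[y,z]-[x+y,z]+[x,y+z]-[x,y],\qquad[x,y]\mapsto[x,y]-[y,x],\]
and the second by $[x,y]\mapsto[x]+[y]-[x+y]$. This is the beginning of Deligne's resolution (\cite{BBM}, 2.1.5). Taking $\RHom$ in presheaves, we put
\[\X(G)=\RHom(C(G),W[1])_\tors\in\D(A).\]
\end{defn}

The object $\X(G)$ is the total complex of $\WW(G)\to\WW(G^2)\to\WW(G^3)\oplus\WW(G^2)$. By \eqref{Wbc}, its formation commutes with arbitrary base change.

\begin{lemma}\label{adjunction}
Let $G\in\Uni_A$ and $M\in\D^c(A)$, and suppose that $\uH^i\G(M)=0$ for $i<0$. There is a bijection
\[\Hom(M,\X(G))\cong\Hom(G,\uH^0\G(M)),\]
natural in $M$ and $G$ and compatible with base change.
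\end{lemma}
\begin{proof}
We have $\RHom(M,\X(G))=\RHom(C(G),\G(M))$. The complex $C(G)$ lies in degrees $\leq0$, and its cohomology in degree $0$ is $G$.
\end{proof}

\section{Unipotent groups over a field}\label{s4}

We first restate Theorem \ref{DG} in our language.

\begin{prop}\label{closed}
Let $k$ be algebraically closed. For $G\in\Uni_k$, put $\M_0(G)=\HH^0\X(G)$.
\begin{enumerate}
\item We have $\X(G)\in\D^{\geq0}(k)$ and $\HH^1\X(G)=0$.
\item The functor $\M_0\colon\Uni_k\to\Dieu_k$ is an exact anti-equivalence with quasi-inverse $\G$. The category $\Dieu_k$ is a Serre subcategory of the heart, and its objects are noetherian.
\item Let $M\in\Dieu_k$. A morphism $M\to\X(G)$ identifies $M$ with $\M_0(G)$ if and only if the corresponding homomorphism $G\to\G(M)$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
Put $J=\varinjlim W_n$ in characteristic $p$, and $J=\Ga$ in characteristic $0$. Under the identifications of Examples \ref{perfect} and \ref{zero}, $\X(G)$ is the complex
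\[J(G)\longrightarrow J(G^2)\longrightarrow J(G^3)\oplus J(G^2).\]
So $\M_0(G)=\Hom(G,J)$. This is an exact anti-equivalence onto the finitely generated modules in the heart, which form a Serre subcategory of noetherian objects. In characteristic $p$ we use Theorem \ref{DG}, up to a Frobenius twist of the module structure. In characteristic $0$ we use that $G$ is a vector group (\cite{DG}, IV, \S2).

A $1$-cocycle of $\X(G)$ is a symmetric factor system with values in some $W_n$, respectively in $\Ga$. It defines an extension $G'$ of $G$ by this group. By exactness of $\M_0$, the inclusion of that group into $J$ extends to $G'$. So the cocycle is a coboundary, which proves (a).

Every $G\in\Uni_k$ is an iterated extension of copies of $\Ga$ and of kernels of epimorphisms $\Ga\to\Ga$ (\cite{DG}, IV, \S2). Since $\M_0(\Ga)=K$, the finitely generated modules in the heart are compact. Conversely, compact objects have finitely generated cohomology. So the image of $\M_0$ is $\Dieu_k$.

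For $M\in\Dieu_k$, the complex $\G(M)(S)=\RHom(M,J(S))$ lies in degrees $\geq0$. Lemma \ref{adjunction} thus gives a natural morphism $G\to\G(\M_0(G))$. It is an isomorphism for $\Ga$, hence for all $G$ by the same d\'evissage. This proves (b), and (c) follows.
\end{proof}

\begin{lemma}\label{field}
Let $k$ be any field, and let $N$ be an object of the heart of $\D(k)$ such that $N_{\bar k}$ is compact. Then $N$ is a finite iterated extension of copies of $K$ and of cones of nonzero endomorphisms of $K$. In particular, $N\in\Dieu_k$.
\end{lemma}
\begin{proof}
In characteristic $0$, this follows from Example \ref{zero}. Let $\operatorname{char}k=p$. Base change to $\bar k$ is exact and conservative on the hearts. So $N$ is noetherian, and its quotients satisfy the same hypothesis. It therefore suffices to find a nonzero subobject of the stated form when $N\neq0$.

In this case $H^0L(N)\neq0$, so there is a nonzero map $K\to N$. Let $N'$ be its kernel. We are done if $N'=0$. Otherwise choose a nonzero element $\phi$ of least degree in
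\[H^0L(N')\subseteq H^0L(K)=k[F].\]
Over $\bar k$, the functor $H^0L$ identifies subobjects of $K$ with left ideals of $\bar k[F]$. The element $\phi$ still has least degree in $\bar k\otimes_kH^0L(N')$, so it generates this left ideal. Hence $\phi\colon K\to N'$ is an isomorphism over $\bar k$, and therefore over $k$. The image of $K\to N$ is then the cone of $\phi\colon K\to K$.
\end{proof}

\begin{lemma}\label{spread}
Let $A$ be a reduced noetherian ring with total ring of fractions $Q$, and let $N\in\Dieu_Q$. There are a nonzerodivisor $f\in A$ and a Dieudonn\'e complex $M\in\D^{\leq0}(A[1/f])$ with $M_Q\cong N$.
\end{lemma}
\begin{proof}
After inverting a nonzerodivisor, $A$ is a product of domains, so we may assume it is a domain. By Lemma \ref{basic}(d), the iterated extension of Lemma \ref{field} spreads out to some $A[1/f]$. In characteristic $0$ only copies of $K$ are needed. In characteristic $p$, we also invert a nonzero coefficient of each $\phi\in A[1/f][F]$ which occurs. Then $\phi$ is injective on $K$ in every geometric fibre. So $\cone(\phi)$, like $K$, is a Dieudonn\'e complex in $\D^{\leq0}$, and both properties are stable under extensions.
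\end{proof}

\section{Representability}\label{s5}

\begin{prop}\label{witt}
Let $M\in\D^c(A)$ and $n\in\ZZ$. There is a bounded complex $U^\bullet$ of finite products of truncated Witt groups with $\tau^{\leq n}U^\bullet\cong\tau^{\leq n}\G(M)$.
\end{prop}
\begin{proof}
By Thomason's theorem (\cite{Tho}, Theorem 2.1), an object of $\D^c(A)$ with trivial class in $K_0$ lies in the triangulated subcategory generated by $K$. This applies to $M\oplus M[r]$ for odd $r$. For large $r$, the second summand does not affect $\tau^{\leq n}\G(-)$. We may therefore assume that $M$ is a complex with a finite, termwise split filtration whose quotients are shifts of $K$.

Then $\G(M)$ is a complex whose underlying graded sheaf is a sum of pairs $W'_\alpha\oplus W''_\alpha$ of copies of $W$, for $1\leq\alpha\leq s$. The differential consists of the maps $\pm V\colon W'_\alpha\to W''_\alpha$, and of elements of $E$ mapping the $\alpha$-th pair to the $\beta$-th pair, for $\beta>\alpha$.

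Each $e\in E$ is an endomorphism of the group scheme $\varprojlim W_m$. So for every $m$ there is $m'$ with $e(V^{m'}W)\subseteq V^mW$. By descending induction on $\alpha$, choose $m_\alpha\geq1$ such that every component from the $\alpha$-th pair to the $\beta$-th pair, $\beta>\alpha$, maps $V^{m_\alpha}W$ into $V^{m_\beta+1}W$. Then
\[\bigoplus_\alpha\big(V^{m_\alpha}W'_\alpha\oplus V^{m_\alpha+1}W''_\alpha\big)\]
is an acyclic subcomplex. Let $U^\bullet$ be the quotient.
\end{proof}

\begin{rem}\label{standard}
Let $h\colon H'\to H$ be a homomorphism of group algebraic spaces of finite presentation over $A$. We use three standard facts.
\begin{enumerate}
\item If $H$ has trivial geometric fibres, then $H=0$. Indeed $H$ is unramified, so its unit section is a surjective open immersion.
\item If $h$ is a monomorphism and $H'$ is flat, then $H/H'$ is an algebraic space of finite presentation, by Artin's theorem (\cite{Sta}, Tag 04S6). It is flat, respectively smooth, if $H$ is.
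\item If $H'$ is flat and $h$ is an epimorphism on geometric fibres, then $h$ is faithfully flat (\cite{EGA}, 11.3.10).
\end{enumerate}
By (a) and (c), a morphism in $\Uni_A$ is an isomorphism if it is so on geometric fibres.
\end{rem}

For a complex $U^\bullet$ as in Proposition \ref{witt}, we write $B^i\subseteq Z^i\subseteq U^i$ for the sheaves of boundaries and cycles.

\begin{lemma}\label{next}
Let $M\in\D^c(A)$. If $\uH^i\G(M)$ is a flat algebraic space for all $i<n$, then $\uH^n\G(M)$ is an algebraic space of finite presentation.
\end{lemma}
\begin{proof}
Choose $U^\bullet$ as above. We have $B^i=0$ for $i\ll0$. Suppose that $B^i$ is smooth of finite presentation, with $i\leq n$. Then so is $U^i/B^i$, and $\uH^i=\ker(U^i/B^i\to U^{i+1})$ is of finite presentation. If $i<n$, it is flat, so $B^{i+1}=(U^i/B^i)/\uH^i$ is smooth of finite presentation. The claim follows by induction.
\end{proof}

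\begin{thm}\label{representable}
If $M\in\Dieu_A$, then $\G(M)$ is concentrated in degree $0$ and belongs to $\Uni_A$.
\end{thm}
\begin{proof}
Restriction to a geometric point is exact on big sites. By Proposition \ref{closed}, the geometric fibres of $\uH^i=\uH^i\G(M)$ are trivial for $i\neq0$, and unipotent for $i=0$. Choose $n\geq1$ with $\uH^i=0$ for $i>n$, and choose $U^\bullet$ accordingly.

By Lemma \ref{next} and Remark \ref{standard}(a), we find inductively that $\uH^i=0$ for $i<0$. The proof of the lemma shows that $B^0$ is smooth of finite presentation. For $1\leq i\leq n$, the map of finitely presented group schemes $U^{i-1}\to Z^i$ is an epimorphism on geometric fibres. So it is faithfully flat. Hence $\uH^i=0$ for $i\geq1$, and $Z^0$ is flat. Thus $\G(M)=Z^0/B^0$ lies in $\Uni_A$.
\end{proof}

\section{The co-Lie complex and deformations}\label{s6}

\begin{defn}
Let $\omega=\omega_A=\bigoplus_{m\geq0}A\,dx_m$ be the conormal module of the zero section of $W_A$, identified with the module of invariant differentials. It is an $(A,E)$-bimodule by pullback. For $N\in D(E)$, put
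\[\ell(N)=\omega\Lot_EN[-1]\in D(A).\]
\end{defn}

The functor $\ell$ commutes with colimits and with base change. Since $dx_0\cdot V=0$ and $dx_m\cdot V=dx_{m-1}$, we have $\ell(K)=A$. So $\ell$ takes $\D^c(A)$ to perfect complexes, and $\D^{\leq0}(A)$ to $D^{\leq0}(A)$. A perfect complex with fibres in degrees $\leq0$ lies in degrees $\leq0$. Hence
\begin{equation}\label{connective}
\ell(M)\in D^{\leq0}(A)\qquad\text{for }M\in\Dieu_A.
\end{equation}

For $G\in\Uni_A$, let $\ell_G$ be the derived pullback of the cotangent complex $\LL_{G/A}$ along the unit section. Algebraic groups are local complete intersections, so $G$ is syntomic over $A$. Thus $\ell_G$ is perfect and commutes with base change.

\begin{prop}\label{colie}
There is a morphism $\ell(\X(G))\to\ell_G$, natural in $G\in\Uni_A$ and compatible with base change, such that the composite $\ell(\M_0(G))\to\ell_G$ is an isomorphism when $A$ is an algebraically closed field.
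\end{prop}
\begin{proof}
For a polynomial $A$-algebra $S$, pulling back invariant forms along points $w\in W(S)$ defines
\[\ell(\WW(S))\longrightarrow\omega\Lot_EW(S)\longrightarrow\omega\otimes_EW(S)\longrightarrow\Omega^1_{S/A},\qquad\eta\otimes w\mapsto w^*\eta.\]
The functor $\WW$ on $A$-algebras is left Kan extended from polynomial algebras, because $L\WW(S)=S$. We obtain a natural map $\ell(\WW(S))\to\LL_{S/A}$ for all $S$. By \'etale descent, this gives the middle arrow in
\[\ell(\X(G))\longrightarrow\ell(\WW(G))\longrightarrow R\Gamma(G,\LL_{G/A})\longrightarrow\ell_G.\]

Now let $A=k$ be algebraically closed. Both $\ell(\M_0(G))$ and $\ell_G$ take short exact sequences to exact triangles. By the d\'evissage used for Proposition \ref{closed}, it suffices to treat $G=\Ga=\Spec k[x]$. The morphism $K=\M_0(\Ga)\to W(k[x])[1]$ is given in degree $-1$ by $1\mapsto[x]$. So the generator $dx_0$ of $\ell(K)$ maps to $\pm dx$.
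\end{proof}

Let $I\subseteq A$ be an ideal and $\bar A=A/I$. We write $E(I)$ for the kernel of the surjection $E_A\to E_{\bar A}$. As $E(I)/VE(I)=I\otimes_AT$, we have
\begin{equation}\label{LEI}
L(E(I)\Lot_{E_A}N)=I\Lot_AL(N).
\end{equation}

\begin{lemma}\label{thick}
Let $N\in D(E_{\bar A})$.
\begin{enumerate}
\item If $I^2=0$, then $E(I)^2=0$, and for $M\in\D(\bar A)$ we have naturally
\[\RHom_{E_{\bar A}}(M,E(I)\Lot_{E_{\bar A}}N)\cong\RHom_{\bar A}(\ell(M),I\Lot_{\bar A}L(N)).\]
\item If $I=gA$ for a nonzerodivisor $g$, then for $M\in\D(A)$ we have naturally
\[\RHom_{E_A}(M,E(I)\Lot_{E_A}N)\cong\RHom_{\bar A}(\ell(M_{\bar A}),L(N)).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S=A[x_0,x_1,\ldots]$, with universal point $x\in W(S)$. The map $T\to S$, $e\mapsto(ex)_0$, sends $F^n$ to the ghost component $w_n$. It is a split injection of $A$-modules, and it turns right multiplication by $e'\in E$ into pullback along $e'\colon W\to W$.

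For $e=\sum V^m[a_{mn}]F^n\in E(I)$, consider the class of $ex$ in
\[W(IS/I^2S)=\Hom_A(\omega,I/I^2\otimes_AS).\]
Addition in this group is coordinatewise, and the $m$-th coordinate of $ex$ is $\sum_na_{mn}w_n$. We therefore obtain a homomorphism of $E_A$-bimodules
\[\theta\colon E(I)\longrightarrow\Hom_{\bar A}(\omega_{\bar A},\,I/I^2\otimes_{\bar A}T_{\bar A}).\]
The ideal $E(I)$ acts trivially on the target. If $I^2=0$, then $\theta$ is injective, so $E(I)^2=0$.

Left multiplication by $V$ is injective on both sides. On its cokernels, $\theta$ induces the projection $I\otimes_AT\to I/I^2\otimes_AT$. Consider the induced morphism
\[E(I)\Lot N\longrightarrow\RHom_{\bar A}(\omega_{\bar A},\,I/I^2\Lot_{\bar A}L(N))[1],\]
where the first tensor product is over $E_{\bar A}$ in case (a) and over $E_A$ in case (b). Applying $L$ to it gives the identity in case (a). In case (b), where $I\cong A$, it gives the isomorphism $T_A\Lot_{E_A}N[-1]\to T_{\bar A}\Lot_{E_{\bar A}}N[-1]$. So the morphism is an $L$-isomorphism. Now apply $\RHom(M,-)$ and the tensor--Hom adjunction.
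\end{proof}

\begin{prop}\label{lift}
Let $I^2=0$ and $X\in\D(A)$. Let $u_0\colon M_0\to X_{\bar A}$ be a morphism with $M_0\in\D^c(\bar A)$ and with cone $C_0$. If
\[\Ext^1_{\bar A}(\ell(M_0),I\Lot_{\bar A}L(C_0))=0,\]
then $u_0$ is the base change of a morphism $u\colon M\to X$ with $M\in\D^c(A)$.
\end{prop}
\begin{proof}
Represent $X$ by a semi-free complex, $M_0$ by a bounded complex of finitely generated projective modules, and $u_0$ by a chain map. Since $E(I)^2=0$, we can lift the terms of $M_0$ to finitely generated projective $E_A$-modules $M^n$. Lift the differential and $u_0$ to linear maps $d$ and $u$. On $C=X\oplus M[1]$, put $\partial(x,m)=(dx+um,-dm)$.

The map $\partial^2$ vanishes on $X$ and modulo $E(I)$, and it commutes with $\partial$. It is therefore a cocycle of degree $2$ in $\Hom^\bullet(M_0[1],E(I)\otimes_{E_{\bar A}}C_0)$. Changing the lifts $(u,d)$ changes this cocycle by an arbitrary coboundary. Its class lies in $\Ext^1(M_0,E(I)\Lot C_0)$, which vanishes by Lemma \ref{thick}(a). So we can arrange that $\partial^2=0$. Then $M$ is a perfect complex and $u$ is a chain map.

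Let $N\in D(E_A)$ with $L(N)=0$, so that $L(N_{\bar A})=0$. Consider the triangle
\begin{equation}\label{triangle}
E(I)\Lot_{E_{\bar A}}N_{\bar A}\longrightarrow N\longrightarrow N_{\bar A}.
\end{equation}
On the outer terms, $\RHom_{E_A}(M,-)$ agrees with $\RHom_{E_{\bar A}}(M_0,-)$. It vanishes on both, on the first by Lemma \ref{thick}(a). Hence $M\in\D^c(A)$ by Lemma \ref{basic}(b).
\end{proof}

\section{A finiteness criterion}\label{s7}

\begin{thm}\label{finiteness}
Let $f\in A$ be a nonzerodivisor and $M\in\D(A)$. Suppose that $M_{A[1/f]}$ is compact, that $M_{A/f^n}$ is compact for all $n\geq1$, and that $\ell(M)$ is perfect. Then $M$ is compact.
\end{thm}
\begin{proof}
Let $j\colon A\to A[1/f]$. By Lemma \ref{basic}, the functor $j_*$ is fully faithful, and the kernel of $j^*$ is generated by the compact object $\iota(A/f)$. We apply the Thomason--Neeman localization theorem (\cite{Nee}, 2.1.4 and 2.1.5). As $j^*M$ is compact, it provides a compact object $P$ and a morphism $P\to M\oplus M[1]$ which becomes invertible under $j^*$. Let $C$ be its cone. It satisfies the same hypotheses as $M$, it has $j^*C=0$, and it suffices to show that $C$ is compact.

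Put $Q=\ell(C)$. This is a perfect complex with $Q[1/f]=0$. So $f^c\cdot\mathrm{id}_Q=0$ in $D(A)$ for some $c\geq0$. Let $g=f^{c+1}$, $I=gA$ and $i\colon A\to\bar A=A/I$.

Since $\bar A$ is a perfect $A$-module, $i^*$ preserves limits as well as colimits, as one sees by applying $L$. It therefore has a left adjoint $i_\sharp$, which preserves compact objects. Let
\[C'=\cone(i_\sharp i^*C\longrightarrow C).\]
As $i_\sharp i^*C$ is compact, it suffices to show that $C'$ is compact. We will prove that $C'\cong\iota(Q)$.

By construction, for $N\in\D(A)$ we have
\begin{equation}\label{dilatation}
\RHom(C',N)=\RHom(C,\fib(N\to i_*i^*N))=\RHom_{E_A}(C,E(I)\Lot_{E_A}N).
\end{equation}
Taking $N$ in the image of $j_*$ shows that $j^*C'=0$. Next take $N=i_*N'$ with $N'\in\D(\bar A)$. By \eqref{LEI}, we may replace $i_*N'$ by $N'$ in the last term of \eqref{dilatation}. Lemma \ref{thick}(b) then gives, naturally in $N'$,
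\[\RHom(i^*C',N')=\RHom_{\bar A}(\bar A\Lot_AQ,L(N'))=\RHom(i^*\iota(Q),N').\]
Hence there is an isomorphism $i^*\iota(Q)\to i^*C'$. It corresponds to a morphism $u\colon Q\to\bar A\Lot_AL(C')$ in $D(A)$. Let $\bar u\colon Q\to(A/f)\Lot_AL(C')$ be its reduction.

The obstruction to lifting $\bar u$ to $L(C')$ is its boundary $Q\to L(C')[1]$. There is a map of short exact sequences from $A\xrightarrow{g}A\to\bar A$ to $A\xrightarrow{f}A\to A/f$ whose first component is $f^c$. So the boundary of $\bar u$ is $f^c$ times the boundary of $u$, and therefore vanishes. A lift of $\bar u$ corresponds to a morphism
\[v\colon\iota(Q)\longrightarrow C'\]
which becomes an isomorphism over $A/f$. Both sides vanish over $A[1/f]$. Thus $f$ is invertible on $L(\cone v)$, while $L(\cone v)[1/f]=0$. It follows that $v$ is an isomorphism.
\end{proof}

\begin{rem}
On the side of groups, $i_\sharp i^*C$ corresponds to the Weil restriction of the reduction modulo $g$. The object $C'$ corresponds to the congruence subgroup of level $g$, that is, to the dilatation along the unit section. The proof identifies this subgroup with its Lie algebra.
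\end{rem}

\section{The functor \texorpdfstring{$\M$}{M}}\label{s8}

\begin{prop}\label{orthogonal}
Let $A$ be noetherian and $M\in\Dieu_A$. If $N\in\D(A)$ is fibrewise $\geq a$, then $\RHom(M,N)\in D^{\geq a}$.
\end{prop}
\begin{proof}
By noetherian induction, we may assume the claim over all proper quotients of $A$.

If $A$ is not reduced, choose $I\neq0$ with $I^2=0$, and use the triangle \eqref{triangle}. Its third term is covered by the induction hypothesis. By Lemma \ref{thick}(a), its first term contributes $\RHom_{\bar A}(\ell(M_{\bar A}),I\Lot_{\bar A}L(N_{\bar A}))$. This lies in $D^{\geq a}$, by \eqref{connective} and Lemma \ref{fibres}.

Let $A$ be reduced. By Lemmas \ref{spread} and \ref{basic}(d), there is a nonzerodivisor $f$ with $j^*M\in\D^{\leq0}(A[1/f])$, where $j\colon A\to A[1/f]$. Let $i_n\colon A\to A/f^n$, and put $\widehat N=\varprojlim_ni_{n*}i_n^*N$. Then $L(\widehat N)$ is the derived $f$-adic completion of $L(N)$. Hence
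\[N=\widehat N\times_{j_*j^*\widehat N}j_*j^*N,\]
as one checks after applying $L$. The complex $\RHom(M,\widehat N)=\varprojlim\RHom(i_n^*M,i_n^*N)$ lies in $D^{\geq a}$ by induction. By Lemma \ref{fibres}, both $N$ and $\widehat N$ lie in $\D^{\geq a}(A)$, so $j^*N$ and $j^*\widehat N$ lie in $\D^{\geq a}(A[1/f])$. As $j^*M\in\D^{\leq0}$, the other two terms also contribute complexes in $D^{\geq a}$.
\end{proof}

\begin{defn}
Let $G\in\Uni_A$. A \emph{fibrewise truncation} of $\X(G)$ is a morphism $M\to\X(G)$ with $M\in\Dieu_A$, whose cone is fibrewise $\geq2$.
\end{defn}

By Proposition \ref{closed}(a), the condition on the cone says that $M_k$ is identified with $\M_0(G_k)$ at every geometric point. Fibrewise truncations are stable under base change. If $A$ is noetherian, Proposition \ref{orthogonal} shows that
\begin{equation}\label{universal}
\Hom(M',M)\xrightarrow{\ \sim\ }\Hom(M',\X(G))\qquad\text{for all }M'\in\Dieu_A.
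\end{equation}
In particular, any two fibrewise truncations are isomorphic over $\X(G)$.

\begin{lemma}\label{criterion}
Let $G\in\Uni_A$ and $M\in\Dieu_A$. A morphism $M\to\X(G)$ is a fibrewise truncation if and only if the corresponding homomorphism $G\to\G(M)$ is an isomorphism.
\end{lemma}
\begin{proof}
By Theorem \ref{representable} and Remark \ref{standard}, the second condition can be checked on geometric fibres. So can the first. Now apply Proposition \ref{closed}(c).
\end{proof}

\begin{thm}\label{existence}
If $A$ is noetherian and $G\in\Uni_A$, then $\X(G)$ has a fibrewise truncation.
\end{thm}
\begin{proof}
Put $X=\X(G)$. By noetherian induction, we may assume the claim over all proper quotients of $A$.

Suppose that $A$ is not reduced, and choose $I\neq0$ with $I^2=0$. Let $M_0\to X_{\bar A}$ be a fibrewise truncation, with cone $C_0$. Then $\ell(M_0)\in D^{\leq0}$ by \eqref{connective}, and $I\Lot_{\bar A}L(C_0)\in D^{\geq2}$ by Lemma \ref{fibres}. So Proposition \ref{lift} provides a lift $M\to X$. It has the same fibres, hence is a fibrewise truncation.

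Now let $A$ be reduced, with total ring of fractions $Q$. By Proposition \ref{closed} and Lemma \ref{field}, the morphism $\tau^{\leq0}X_Q\to X_Q$ is a fibrewise truncation. By Lemmas \ref{spread} and \ref{basic}(d), it spreads out to a morphism
\[M_U\longrightarrow j^*X,\qquad j\colon A\to A[1/f],\]
where $f$ is a nonzerodivisor and $M_U\in\D^{\leq0}(A[1/f])$ is a Dieudonn\'e complex. The corresponding map $G_{A[1/f]}\to\G(M_U)$ of finitely presented algebraic spaces is an isomorphism over $Q$. After replacing $f$ by a multiple, it is an isomorphism. Then $M_U\to j^*X$ is a fibrewise truncation, by Lemma \ref{criterion}.

Let $i_n\colon A\to A_n=A/f^n$. By induction, there are fibrewise truncations $M_n\to X_{A_n}$. Let $C_n$ be their cones. By uniqueness, we can choose isomorphisms $(C_{n+1})_{A_n}\cong C_n$ under $X_{A_n}$. We obtain a morphism
\[X\longrightarrow\widehat C=\varprojlim_ni_{n*}C_n,\]
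and $\widehat C\in\D^{\geq2}(A)$ by Lemma \ref{fibres}.

We claim that $\widehat C_{A_m}\to C_m$ is an isomorphism for all $m$. Since $A_m$ is a perfect $A$-module,
\[L(\widehat C_{A_m})=\varprojlim_{n\geq m}\ (A_m\Lot_AA_n)\Lot_{A_n}L(C_n).\]
The complex $A_m\Lot_AA_n$ has cohomology $A_m$ in degrees $0$ and $-1$. In degree $-1$, the transition maps are multiplication by $f$, so this part of the tower is pro-zero. The limit is therefore $L(C_m)$, as claimed.

Let $X'=\fib(X\to\widehat C)$, so that $X'_{A_m}\cong M_m$ over $X_{A_m}$. The composite $M_U\to j^*X\to j^*\widehat C$ vanishes, because its source lies in $\D^{\leq0}$ and its target in $\D^{\geq2}$. Choose a lift $M_U\to j^*X'$, and put
\[M=X'\times_{j_*j^*X'}j_*M_U.\]
The morphism $M\to X$ restricts to $M_U\to j^*X$ over $A[1/f]$, and to $M_m\to X_{A_m}$ over $A_m$. In particular, it is a fibrewise truncation over every residue field.

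It remains to see that $M$ is compact. By Proposition \ref{colie}, the composite $\ell(M)\to\ell(X)\to\ell_G$ is an isomorphism on all geometric fibres. By Lemma \ref{fibres}, it is an isomorphism. So $\ell(M)$ is perfect, and Theorem \ref{finiteness} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The functor is well defined by Theorem \ref{representable}, and it commutes with base change by construction.

Let $A$ be noetherian. Then $\G$ is essentially surjective, by Theorem \ref{existence} and Lemma \ref{criterion}. Let $M,M'\in\Dieu_A$ and $G=\G(M)$. The identity of $G$ corresponds to a fibrewise truncation $M\to\X(G)$. By \eqref{universal} and Lemma \ref{adjunction}, the map induced by $\G$,
\[\Hom(M',M)\longrightarrow\Hom(M',\X(G))=\Hom(\G(M),\G(M')),\]
is bijective.

In general, write $A$ as the union of its finitely generated $\ZZ_{(p)}$-subalgebras $A_\lambda$. On both sides, morphisms are compatible with this colimit. So it suffices to show that every object of $\Dieu_A$, respectively $\Uni_A$, comes from an object of the same kind over some $A_\lambda$. It certainly comes from a compact object, respectively from a flat group space of finite presentation.

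Call a point of $\Spec A_\lambda$ good if the fibre there lies in the heart, respectively is unipotent. If $y$ is good, so are all points of a dense open subset of its closure. For complexes, this follows from Lemmas \ref{spread} and \ref{basic}(d). For groups, spread out an embedding of the fibre into a group of unipotent upper triangular matrices. Thus the bad points form subsets which are closed in the constructible topology. They are compatible with pullback, and their inverse limit is empty. By compactness, one of them is empty. This proves the equivalence.

An exact triangle of Dieudonn\'e complexes gives an exact triangle of sheaves, that is, a short exact sequence. Conversely, let $0\to G'\to G\to G''\to0$ be exact in $\Uni_A$. The morphism $\M(G'')\to\M(G)$ is injective on geometric fibres by Proposition \ref{closed}(b). So its cone is a Dieudonn\'e complex, and $\G$ takes this cone to $G'$.
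\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Apply Proposition \ref{witt} to $\M(G)$. The proof of Theorem \ref{representable} shows that $G=Z^0/B^0$, with $Z^0$ flat and $B^0$ smooth.
\end{proof}

\begin{cor}\label{formulas}
Let $G,H\in\Uni_A$.
\begin{enumerate}
\item For every $A$-algebra $S$, we have $R\Gamma_{\mathrm{fppf}}(S,G)=\RHom_{E_A}(\M(G),W(S)[1])$.
\item We have $\Ext^i(\M(H),\M(G))=\Ext^i(G,H)$ for all $i\leq1$. In particular, $H^iL(\M(G))=\Ext^i(G,\Ga)$ for $i\leq1$.
\item We have $\ell(\M(G))\cong\ell_G$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) is \eqref{sections}. For $i<0$, both sides of (b) vanish, by Proposition \ref{orthogonal} and passage to the limit. For $i=0$ it is Theorem \ref{main}. For $i=1$, note that $\Uni_A$ is closed under extensions. So every extension comes from a triangle, and by full faithfulness the triangle splits if the extension does. Part (c) follows from Proposition \ref{colie} and Lemma \ref{fibres} when $A$ is noetherian, and by base change in general.
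\end{proof}

\section{Flat cohomology}\label{s9}

Let $Y$ be a quasi-compact separated $\ZZ_{(p)}$-scheme. Fix a finite affine open covering, and let $\Spec B_J$ be the intersections indexed by the nonempty subsets $J$ of the index set. Put
\[\D(Y)=\varprojlim_J\D(B_J).\]
The adjoint functors $\iota$ and $L$ commute with base change. They therefore induce an adjunction between $D_{\mathrm{qc}}(Y)=\varprojlim_JD(B_J)$ and $\D(Y)$, in which $L$ is conservative and preserves colimits. The category $D_{\mathrm{qc}}(Y)$ is compactly generated by the perfect complexes $\mathcal E$ (\cite{Nee}, Proposition 2.5). Hence $\D(Y)$ is compactly generated by the objects $\iota(\mathcal E)$.

\begin{prop}\label{global}
Let $G$ be a flat group algebraic space of finite presentation over $Y$ with unipotent geometric fibres. The complexes $\M(G_{B_J})$ form an object $\M(G)\in\D(Y)$. It lies in the thick subcategory generated by the $\iota(\mathcal E)$, with $\mathcal E$ perfect.
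\end{prop}
\begin{proof}
By Corollary \ref{formulas}(b), the mapping spaces between Dieudonn\'e complexes are discrete. So Theorem \ref{main} is an equivalence of $\infty$-categories, natural in the base ring, and the $\M(G_{B_J})$ define an object of the limit. The functor $\RHom(\M(G),-)$ is a finite limit of functors which preserve colimits. Thus $\M(G)$ is compact, and so lies in the thick subcategory generated by the compact generators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cohomology}]
Let $\pi^*\colon\D(A)\to\D(Y)$ be the base change functor. Consider the objects $M\in\D(Y)$ for which the functor $\RHom(M,\pi^*(-))$ on $\D(A)$ is corepresented by a compact object. They form a thick subcategory.

Let $\mathcal E$ be a perfect complex on $Y$. Then $P=R\Gamma(Y,\mathcal E^\vee)$ is perfect over $A$ (\cite{Sta}, Tag 0B91). By the projection formula, for $N'\in\D(A)$,
\[\RHom(\iota(\mathcal E),\pi^*N')=P\Lot_AL(N')=\RHom(\iota(P^\vee),N').\]
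So our subcategory contains $\iota(\mathcal E)$. By Proposition \ref{global}, it contains $\M(G)$. Let $N\in\D^c(A)$ be the corepresenting object.

The rings $B_J$ are flat over $A$. By \eqref{Wbc} and Corollary \ref{formulas}(a), we obtain, naturally in $S$,
\begin{align*}
\G(N)(S)&=\RHom(\M(G),\pi^*\WW(S))\\
&=\varprojlim_J\RHom(\M(G_{B_J}),\WW(B_J\otimes_AS))=R\Gamma_{\mathrm{fppf}}(Y_S,G).
\end{align*}
Thus $R\pi_*G\cong\G(N)$, and (b) follows from Lemma \ref{next}. If $A$ is a field, then $N$ is bounded for the $t$-structure, and each $\HH^i(N)$ is a Dieudonn\'e complex; this follows from Proposition \ref{closed}(b) and Lemma \ref{field}. Hence $R^i\pi_*G=\G(\HH^{-i}N)$, which proves (a).
\end{proof}

\begin{rem}
The proof shows that $R\Gamma_{\mathrm{fppf}}(Y,G)$ lies in the thick subcategory of $D(\ZZ)$ generated by $A$. So if $A$ is a finite ring, all groups $H^i_{\mathrm{fppf}}(Y,G)$ are finite.
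\end{rem}

\section{Examples}\label{s10}

\begin{ex}
Let $k$ be any field of characteristic $p$. Since $V^m[a]F^n\cdot V=V^{m+1}[a^p]F^n$, we have $K=E/EV$. The images of the $V^mE$ define a separated filtration on this module. Its graded pieces are $k[F]$ for $m=0$, and $k[F]/k^p[F]$ for $m>0$. The endomorphisms of $K$ are the right multiplications by the elements $\psi=\sum[a_n^p]F^n$. If $\psi\neq0$, it is injective on each graded piece.

By Lemma \ref{field}, the Dieudonn\'e complexes over $k$ are therefore exactly the $E_k$-modules admitting a finite filtration with quotients of the form $E/EV$ or $E/(EV+E\psi)$. Theorem \ref{main} classifies unipotent groups over $k$ by these modules, without a choice of $p$-basis.
\end{ex}

\begin{ex}
Let $A=\ZZ_{(p)}$, and let $G\subseteq W_2$ be defined by $x_0^p+px_1=x_0$. Its generic fibre is $\Ga$, and its special fibre is $\underline{\FF_p}\times\Ga$. It is the kernel of the epimorphism $W/V^2W\to W/VW$ induced by $F-1$. Since $(F-1)V^2=V(p-V)$, the group $G$ is quasi-isomorphic to
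\[W\xrightarrow{\ (V^2,\;p-V)\ }W\oplus W\xrightarrow{\ (F-1,\;-V)\ }W.\]
Its Dieudonn\'e complex is the transposed complex $E\to E^2\to E$, in degrees $-2,-1,0$.
\end{ex}

The last example explains why complexes are needed, even for affine \'etale groups over a regular ring.

\begin{ex}\label{counter}
Let $A=\FF_p[t_1,t_2,t_3]$, with $\mathfrak m=(t_1,t_2,t_3)$ and $t=t_1t_2t_3$. Put $U=D(t)$ and $U_i=D(t/t_i)$, so that $U_i\cap U_j=U$ for $i\neq j$. Choose pairwise independent vectors $v_1,v_2,v_3\in\FF_p^2$ with sum zero. Let $G$ be the open subgroup of the constant group $\FF_p^2$ whose component indexed by $v$ is $\Spec A$ if $v=0$, is $U_i$ if $v\in\FF_p^\times v_i$, and is $U$ otherwise. It is affine and \'etale.

For $U'=D(h)$, let $H_{U'}$ be the extension by zero of $\underline{\FF_p}$ from $U'$. It is the kernel of the \'etale epimorphism $1-h^{p-1}F$ of $\Ga$. So $\M(H_{U'})$ is the cone of an endomorphism of $K$, and $H^2L(\M(H_{U'}))=0$ by \eqref{LK}. It is also the cokernel of $p$ on the free abelian sheaf on $U'$. Hence $\Hom(H_{U'},\Ga)=\Ext^1(H_{U'},\Ga)=\OO(U')$. The vectors $v_i$ define an exact sequence
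\[0\longrightarrow H_U\longrightarrow H_{U_1}\oplus H_{U_2}\oplus H_{U_3}\longrightarrow G\longrightarrow0.\]
From it we obtain the exact sequence
\[0\longrightarrow\Hom(G,\Ga)\longrightarrow\bigoplus_i\OO(U_i)\longrightarrow\OO(U)\longrightarrow H^3_{\mathfrak m}(A)\longrightarrow0.\]
Using Corollary \ref{formulas}(b), we likewise obtain $H^2L(\M(G))=H^3_{\mathfrak m}(A)\neq0$. So $L(\M(G))$ has cohomology in degrees $0$ and $2$. In particular, $\M(G)$ is not $L$-isomorphic to a module, nor to a two-term complex of Cartier modules of formal Lie groups. Moreover,
\[\Tor_1^A(\Hom(G,\Ga),A/\mathfrak m)=\Tor_3^A(H^3_{\mathfrak m}(A),A/\mathfrak m)=\FF_p,\]
so $\Hom(G,\Ga)$ is not flat.

Finally, let $\chi_i\colon G\to\Ga$ take the value $0$ on $v_i$, and the values $1/t_i$ and $-1/t_i$ on the other two vectors. The two coordinate functions of $\FF_p^2$ generate the idempotents of all components of $G$. On each component, the $\chi_i$ then generate its ring of functions over $A$. These five homomorphisms define a closed embedding $G\hookrightarrow\Ga^5$. Hence $G$ is a counterexample to Conjecture 8.2 of \cite{Pog}.
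\end{ex}

\end{document}
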